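\documentclass[11pt]{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\numberwithin{equation}{section}

\DeclareMathOperator{\im}{Im}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Positive entropy in piecewise linear standard maps]{Positive entropy in piecewise linear standard maps with elliptic islands}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the piecewise linear standard map has both positive metric entropy and an elliptic island for a set of parameters of positive Lebesgue measure. This solves the piecewise linear analogue of Sinai's positive entropy problem, for which, to our knowledge, only countably many such parameters were known. Our parameters have full density at the threshold below which the island appears. The derivative of an iterate of the map is a word in two parabolic matrices, and we bound the norms of all these words from below at once. The proof isolates, at every scale of the parameter, the subwords on which ping-pong fails.
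\end{abstract}

\maketitle

\section{Introduction}
\subsection{Background and main results}
An area-preserving map with an elliptic island is usually expected to have a chaotic sea of positive area as well. Proving this for a given family of maps is an old problem; see \cite{strelcyn}. For a continuous function $\phi\colon\R/\Z\to\R$ and a parameter $\mu>0$, consider the homeomorphism
\begin{equation}\label{eq map}
    f_\mu(x,y)=\big(x+y+\mu\phi(x),\;y+\mu\phi(x)\big)
\end{equation}
of $\T^2=\R^2/\Z^2$, and let $h(f_\mu)$ be its entropy with respect to area.

When $\phi(x)=\sin2\pi x$ this is Chirikov's standard map, and Sinai's problem \cite{sinai} is to show that $h(f_\mu)>0$ for a set of parameters of positive measure. There are strong results for modifications of this map. Berger and Turaev \cite{berger-turaev} obtain positive entropy after a $C^\infty$-small perturbation, and Blumenthal, Xue and Young \cite{bxy} obtain positive Lyapunov exponents after adding a small noise. Smooth maps that have both an island and positive entropy were constructed by Przytycki \cite{przytycki} and Liverani \cite{liverani}.

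The \emph{piecewise linear standard map}, introduced by Wojtkowski \cite{woj81} as a model for this problem, is the case
\begin{equation}\label{eq tent}
    \phi(x)=\lvert x\rvert-\tfrac14\qquad\text{for }\lvert x\rvert\le\tfrac12 .
\end{equation}
For $\mu\ge4$ it has an invariant cone field and positive entropy \cite{woj81}. For $0<\mu<4$ the map is affine near the fixed point $(-\frac14,0)$, with trace $2-\mu$, so that this point is surrounded by an island of invariant ellipses. Wojtkowski proved that the entropy is positive when $\mu=2+2\cos(\pi/n)$ with $n\ge2$ \cite{woj81}, and along a sequence of parameters tending to $0$ \cite{woj82}. Bullett \cite{bullett} studied the invariant circles of the family.

Wojtkowski's proofs for $\mu<4$ use the exact geometry of the map at the chosen parameters. As far as we know, positive entropy has been established for only countably many $\mu\in(0,4)$, and Sinai's problem has remained open in this range. Our first main result solves it.

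\begin{theorem}\label{tent theorem}
    Let $f_\mu$ be the piecewise linear standard map. There is $\kappa>0$ such that for every sufficiently small $t>0$,
    \[h(f_\mu)\ge0.33\]
    for all $\mu\in[4-t,4]$ outside a set of measure at most $\exp(-\kappa t^{-1/4})$. In particular, the set of $\mu\in(0,4)$ for which $f_\mu$ has both an elliptic island and positive entropy has positive Lebesgue measure.
\end{theorem}

The proof applies to other piecewise linear functions, and to state the result we need some notation.

\begin{definition}\label{def admissible}
    A continuous function $\phi\colon\R/\Z\to\R$ is \emph{admissible} if it is piecewise linear with finitely many pieces, none of its slopes is $0$, and its largest negative slope is $-1$. The last condition only fixes the scale of $\mu$. Let $S$ be the set of slopes, and let $p_\sigma$ be the length of the set where $\phi'=\sigma$. For $\sigma',\sigma\in S$ put
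    \[\lambda(\sigma',\sigma)=\begin{cases}\lvert2+4\sigma\rvert-1&\text{if }\sigma'\sigma>0,\\ \lvert2+4\sigma\rvert&\text{if }\sigma'\sigma<0,\end{cases}\]
    and define
    \[\Lambda(\phi)=\sum_{\sigma',\sigma\in S}p_{\sigma'}p_\sigma\log\lambda(\sigma',\sigma),\qquad H(\phi)=-\sum_{\sigma\in S}p_\sigma\log p_\sigma .\]
\end{definition}

The number $\Lambda(\phi)$ is the lower bound on the entropy that the cone field gives at $\mu=4$. For most parameters just below $4$ we lose little more than the entropy $H(\phi)$ of the slopes.

\begin{theorem}\label{general theorem}
    Let $\phi$ be admissible and let $\eps>0$. There is $\kappa>0$ such that for every sufficiently small $t>0$,
    \[h(f_\mu)\ge\Lambda(\phi)-H(\phi)-\eps\]
    for all $\mu\in[4-t,4]$ outside a set of measure at most $\exp(-\kappa t^{-1/4})$.
\end{theorem}

\begin{example}
    Let $b>1$ and $0<\eta<\frac12$. Suppose that $\phi$ has slope $-1$ on an interval of length $\eta$, vanishes at the midpoint of this interval, and has slopes $\pm b$ elsewhere. Then $f_\mu$ has an elliptic island for every $\mu\in(0,4)$. We have $\Lambda(\phi)\ge(1-\eta)\log(4b-3)$ and $H(\phi)\le\log3$, while $\lVert Df_\mu\rVert\le7b$. By the entropy formula \eqref{eq pesin} below, for the parameters given by Theorem \ref{general theorem} the set of points with a positive Lyapunov exponent has area at least
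    \[\frac{(1-\eta)\log(4b-3)-\log3-\eps}{\log7b}.\]
    This is close to $1$ when $\eta$ is small and $b$ is large.
\end{example}

Both theorems follow from a statement about words. Let
\[A=\begin{pmatrix}1&1\\0&1\end{pmatrix},\qquad B_z=\begin{pmatrix}1&0\\z&1\end{pmatrix},\]
so that $Df_\mu(x,y)=AB_{\mu\sigma}$ where $\sigma=\phi'(x)$. For a word $w=\sigma_1\cdots\sigma_n$ in the alphabet $S$, of length $\lvert w\rvert=n$, we write
\[M_w(z)=AB_{z\sigma_n}\cdots AB_{z\sigma_1},\qquad p(w)=p_{\sigma_1}\cdots p_{\sigma_n},\]
and we let $P_w(z)$ be the upper right entry of $M_w(z)A$. When $S=\{\pm1\}$, these are among the polynomials that Lyndon and Ullman \cite{lyndon} used to find relators in the group $\langle A,B_\mu\rangle$.

\begin{theorem}\label{word theorem}
    Let $\phi$ be admissible and let $\eps>0$. There are $C,\kappa>0$ such that for every sufficiently small $t>0$, and all $\mu\in[4-t,4]$ outside a set of measure at most $\exp(-\kappa t^{-1/4})$, every word $w$ satisfies
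    \[\lvert P_w(\mu)\rvert\ge C^{-1}e^{-\eps\lvert w\rvert}\,p(w)\,\lvert P_w(4)\rvert .\]
\end{theorem}

Since the estimate holds for every word, we do not need to know which words occur along the orbits of $f_\mu$, or how they change with $\mu$.

Our starting point is the work of Yaari \cite{yaari} on the groups $\langle A,B_\mu\rangle$. He showed that for $\mu$ slightly less than $4$, ping-pong fails only because of long repetitions of $AB_\mu^{-1}$ or its inverse. By cutting a word into subwords that play ping-pong and subwords that do not, he proved that every relator contains such a repetition, of length at least of order $(4-\mu)^{-1/2}$. Lemma \ref{lemma long} is a counting version of this result for our words. It is not enough by itself, because one bad subword can cancel the growth of arbitrarily long good subwords on its two sides. We therefore repeat the decomposition at a sequence of finer and finer scales of $\mu$. At each scale we isolate the subwords responsible for cancellation, which we call resonant, and we discard the parameters for which their total weight is too large. The main point is that a word with several resonances can be cut between them at almost no cost (Proposition \ref{prop split}). This is what yields the coefficient $1$ in front of $H(\phi)$. Theorem \ref{tent theorem} needs a coefficient smaller than $\Lambda(\phi)/H(\phi)\approx1.48$.

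Several other ingredients have a history. Inductive exclusion of parameters goes back to Jakobson \cite{jakobson} and to Benedicks and Carleson \cite{bc}. The use of a negative moment of order less than $1$ follows Aizenman and Molchanov \cite{am}, and moving the parameter into the complex plane follows Herman \cite{herman} and Avila and Krikorian \cite{ak}. Bounds that hold simultaneously for a large class of matrix products, for most values of a parameter, were asked for by Bochi and Fayad \cite{bochi-fayad} and obtained by Fayad and Krikorian \cite{fk} and by Avila and Roblin \cite{ar}. In those two papers the matrix that carries the parameter occurs with vanishing frequency, whereas here every letter carries it.

In Section \ref{section words} we study the polynomials $P_w$ and prove the decomposition. Section \ref{section results} contains the exclusion of parameters and the proofs of the theorems. Our results concern only piecewise linear maps and parameters near $4$, and in Section \ref{section discussion} we discuss what is left open.

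\section{Ping-pong and resonant words}\label{section words}
Throughout this section $S\subseteq(-\infty,-1]\cup(0,\infty)$ is a fixed finite alphabet. For a nonempty word $w$, we obtain $w^-$ by deleting its last letter, ${}^-w$ by deleting its first letter, and $\overline w$ by reversing it. The empty word has $P_w=1$.

The polynomial $P_w$ is the first coordinate of $M_w(z)(1,1)^{T}$. Multiplying out gives $P_\sigma=2+z\sigma$ and $P_{w\sigma}=(2+z\sigma)P_w-P_{w^-}$. Hence
\begin{equation}\label{eq det}
    P_w(z)=\det K_w(z),\qquad K_w(z)=D_n+z\Sigma_w ,
\end{equation}
where $n=\lvert w\rvert$, $\Sigma_w=\operatorname{diag}(\sigma_1,\dots,\sigma_n)$, and $D_n$ is the tridiagonal matrix with $2$ on the diagonal and $-1$ next to it. The matrix $D_n$ is positive definite, with eigenvalues
\begin{equation}\label{eq eigenvalues}
    4-4\sin^2\frac{\pi k}{2(n+1)},\qquad 1\le k\le n .
\end{equation}
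It follows from \eqref{eq det} that $P_{\overline w}=P_w$, and that for nonempty $u$ and $v$,
\begin{equation}\label{eq continuant}
    P_{uv}=P_uP_v-P_{u^-}P_{{}^-v}.
\end{equation}
We begin with the ping-pong argument at the threshold.

\begin{lemma}\label{lemma pingpong}
    For all words $w=\sigma_1\cdots\sigma_n$, $u$ and $v$,
    \[\lvert P_w(4)\rvert\ge\prod_{k=2}^n\lambda(\sigma_{k-1},\sigma_k)\ge1\qquad\text{and}\qquad\lvert P_{uv}(4)\rvert\le2\lvert P_u(4)P_v(4)\rvert .\]
\end{lemma}
\begin{proof}
    Let $r_k=P_{\sigma_1\cdots\sigma_k}(4)/P_{\sigma_1\cdots\sigma_{k-1}}(4)$. Then $r_1=2+4\sigma_1$ and $r_k=2+4\sigma_k-1/r_{k-1}$. The number $2+4\sigma$ has the sign of $\sigma$ and has modulus at least $2$. By induction, $r_k$ has the sign of $\sigma_k$ and $\lvert r_k\rvert\ge1$, and the recursion then gives $\lvert r_k\rvert\ge\lambda(\sigma_{k-1},\sigma_k)$ for $k\ge2$. This proves the first claim. It also shows that $\lvert P_{u^-}(4)\rvert\le\lvert P_u(4)\rvert$ and, by reversal, that $\lvert P_{{}^-v}(4)\rvert\le\lvert P_v(4)\rvert$. The second claim now follows from \eqref{eq continuant}.
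\end{proof}

We may therefore normalize the polynomials by
\[R_w(z)=P_w(z)/P_w(4).\]
Zeros will always be counted with multiplicity, and $N_w(J)$ is the number of zeros of $P_w$ in an interval $J$. The next lemma shows that a zero near $4$ can only come from a long subword of a particular form.

\begin{lemma}\label{lemma long}
    The polynomial $P_w$ has degree $\lvert w\rvert$, and its zeros are real and smaller than $4$. Let $m_1,\dots,m_r$ be the lengths of the maximal subwords of $w$ that consist of negative letters. Then for $0<t<4$,
    \[N_w\big([4-t,\infty)\big)\le\sum_{i=1}^r\lfloor m_i\sqrt t\rfloor\le\lvert w\rvert\sqrt t .\]
    In particular, if $P_w$ has a zero in $[4-t,4]$ then $w$ contains at least $t^{-1/2}$ consecutive negative letters.
\end{lemma}
\begin{proof}
    The matrix $Q=D_n^{-1/2}\Sigma_wD_n^{-1/2}$ is symmetric and invertible, and $P_w(z)=\det D_n\cdot\det(I+zQ)$. Thus the zeros of $P_w$ are the numbers $-1/\nu$, where $\nu$ runs over the eigenvalues of $Q$. By Sylvester's law of inertia, $m_1+\dots+m_r$ of the zeros are positive.

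    Put $\mu=4-t$. The number of zeros in $(0,\mu)$ is the number of negative eigenvalues of $I+\mu Q$, and hence of $K_w(\mu)$. The principal submatrix of $K_w(\mu)$ on the negative letters is bounded above by the direct sum of the matrices $D_{m_i}-\mu I$. By the min-max principle, $K_w(\mu)$ has at least as many negative eigenvalues as this direct sum. Therefore $N_w([\mu,\infty))$ is at most the total number of eigenvalues of $D_{m_1},\dots,D_{m_r}$ in $[\mu,\infty)$.

    By \eqref{eq eigenvalues} and the inequality $\sin x\ge2x/\pi$ on $[0,\pi/2]$, such an eigenvalue of $D_m$ has index $k\le(m+1)\sqrt t/2\le m\sqrt t$. This proves the bound. Taking $t$ small shows that there are no zeros in $[4,\infty)$.
\end{proof}

\begin{lemma}\label{lemma start}
    Let $0<t\le\frac12$, $a\in[4-t,4]$ and $0<\delta\le1$. Then every word $w$ satisfies
    \[\lvert R_w(a+i\delta)\rvert\ge\exp\Big(-\lvert w\rvert\sqrt{2t}\,\big(2+\log\tfrac1\delta\big)\Big).\]
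\end{lemma}
\begin{proof}
    Write $n=\lvert w\rvert$ and $z=a+i\delta$. Then $\lvert R_w(z)\rvert=\prod_\zeta\lvert z-\zeta\rvert/(4-\zeta)$, the product being over the zeros of $P_w$. By Lemma \ref{lemma long}, for every $s>0$ at most $n\sqrt s$ zeros satisfy $4-\zeta\le s$; for $s\ge1$ this is trivial. In particular, at most $n\sqrt{2t}$ zeros satisfy $4-\zeta\le2t$, and each of them contributes a factor of at least $\delta$. Any other zero contributes at least $1-\frac{t}{4-\zeta}\ge\exp\big(-\frac{2t}{4-\zeta}\big)$, and
    \[\sum_{4-\zeta>2t}\frac{2t}{4-\zeta}\le2t\int_{2t}^\infty\frac{n\sqrt s}{s^2}\,ds=2n\sqrt{2t}.\qedhere\]
\end{proof}

To go closer to the real axis we will cut words into pieces. Let $\HH$ be the upper half-plane, with hyperbolic metric $d$. By the Schwarz--Pick lemma, a holomorphic map $F\colon\HH\to\HH$ satisfies
\begin{equation}\label{eq pick}
    \lvert F'(z)\rvert\le\frac{\im F(z)}{\im z}.
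\end{equation}
Consequently, $\log\lvert F\rvert$ and $\log\im F$ are $1$-Lipschitz with respect to $d$. We also recall that
\begin{equation}\label{eq distance}
    e^{d(z,z')}\le2\cosh d(z,z')=2+\frac{\lvert z-z'\rvert^2}{\im z\,\im z'}.
\end{equation}

\begin{lemma}\label{lemma cut}
    Let $w=u\sigma v$, where $\sigma$ is a letter and the words $u,v$ may be empty.
    \begin{enumerate}
        \item The function $G(z)=zP_u(z)P_v(z)/P_w(z)$ maps $\HH$ into $\HH$.
        \item For every interval $J\subseteq(0,\infty)$ we have $\lvert N_w(J)-N_u(J)-N_v(J)\rvert\le1$.
        \item There is $C_0\ge1$, depending only on $S$, such that for $z=a+i\delta$ with $3\le a\le4$ and $0<\delta\le1$,
        \[\lvert R_w(z)\rvert\ge C_0^{-1}\delta\,\lvert R_u(z)R_v(z)\rvert .\]
    \end{enumerate}
\end{lemma}
\begin{proof}
    Let $z\in\HH$ and $k=\lvert u\rvert+1$. Let $e_k$ be the $k$-th standard basis vector, and put $\xi=zK_w(z)^{-1}e_k$. By Cramer's rule, $\xi_k=G(z)$. Since $z^{-1}K_w(z)=z^{-1}D_n+\Sigma_w$ and $\Sigma_w$ is real,
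    \[-\im\xi_k=\im\big\langle z^{-1}K_w(z)\xi,\xi\big\rangle=\im(z^{-1})\,\langle D_n\xi,\xi\rangle<0 .\]
    This proves (1). The real zeros and poles of a real rational function that maps $\HH$ into $\HH$ are simple and alternate, which gives (2).

    For (3), let $z_*=8i/\min_{\sigma'\in S}\lvert\sigma'\rvert$. As $\lVert D_n\rVert\le4$, we have $\lVert K_w(z_*)^{-1}\rVert\le\frac14$, so $\lvert G(z_*)\rvert\le\lvert z_*\rvert/4$. By \eqref{eq distance} and the Lipschitz property of $\log\lvert G\rvert$, it follows that $\lvert G(z)\rvert\le C/\delta$ with $C$ depending only on $S$. It remains to note that $\lvert z\rvert\ge1$, and that $\lvert P_w(4)\rvert\le4\lvert2+4\sigma\rvert\,\lvert P_u(4)P_v(4)\rvert$ by Lemma \ref{lemma pingpong}.
\end{proof}

Part (3) allows us to cut a word anywhere, at the price of a factor $\delta$. This is too expensive to be paid at every resonance. We will do better by choosing the place of the cut.

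\begin{definition}\label{def resonant}
    Let $z=a+i\delta\in\HH$ and let $\ell$ be a positive integer. A nonempty word $w$ is \emph{resonant} for $(z,\ell)$ if $P_wP_{w^-}$ has a zero $\zeta$ with $\lvert\zeta-a\rvert\le\ell^7\delta$.
\end{definition}

\begin{proposition}\label{prop split}
    Let $\ell\ge8$, $z=a+i\delta$, $z'=a'+i\delta'$ and $\rho=\delta/\delta'$. Suppose that
    \[3\le a\le4,\qquad\lvert a-a'\rvert\le\delta/2,\qquad0<\delta'\le\delta\le\ell^{-7}\rho^{-2}.\]
    Put $J=[a-\ell^2\delta/2,\,a+\ell^2\delta/2]$, and let $w$ be a word with $\lvert w\rvert\le\ell$.
    \begin{enumerate}
        \item If $N_w(J)=0$ then $\lvert R_w(z')\rvert\ge(1-4/\ell)\lvert R_w(z)\rvert$.
        \item If $N_w(J)\le1$ then $\lvert R_w(z')\rvert\ge(6\rho)^{-1}\lvert R_w(z)\rvert$.
        \item If $N_w(J)\ge2$ then $w=uv$, where $u$ and $v$ are resonant for $(z,\ell)$, $N_u(J)\le1$, and
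        \[\lvert R_w(z')\rvert\ge(256\,\ell^5\rho^2)^{-1}\,\lvert R_u(z')R_v(z')\rvert .\]
    \end{enumerate}
\end{proposition}
\begin{proof}
    We have $\lvert z-z'\rvert^2\le2\delta^2$. A zero $\zeta\notin J$ therefore satisfies $\lvert z'-\zeta\rvert\ge(1-4/\ell^2)\lvert z-\zeta\rvert$, and there are at most $\ell$ such zeros. This proves (1). Every real $\zeta$ satisfies $\lvert z-\zeta\rvert\le\lvert z'-\zeta\rvert+2\delta\le3\rho\lvert z'-\zeta\rvert$. As $1-4/\ell\ge\frac12$, this proves (2).

    We turn to (3). For a nonempty word $u$, let
    \[F_u(\omega)=\frac{\omega P_{u^-}(\omega)}{P_u(\omega)},\qquad\vartheta(u)=\frac{\im F_u(z)}{\lvert F_u(z)\rvert}=\sin\arg F_u(z).\]
    By Lemma \ref{lemma cut}(1), $F_u$ maps $\HH$ into $\HH$. Put $\tau=\ell^{-5}/2$, and call a word \emph{quiet} if $\vartheta<\tau$ on each of its nonempty prefixes, the word itself included.

    We claim that a quiet word $q$ of length $k\le\ell$ has $N_q(J)=0$. If $q_1,\dots,q_k$ are its nonempty prefixes, then $P_q(\omega)=\omega^k/\prod_iF_{q_i}(\omega)$. By \eqref{eq pick} we have $\delta\lvert F_{q_i}'(z)/F_{q_i}(z)\rvert\le\vartheta(q_i)<\tau$, and also $\delta/\lvert z\rvert\le\tau$. Summing over the zeros $\zeta$ of $P_q$, we obtain
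    \[\sum_\zeta\frac{\delta^2}{\lvert z-\zeta\rvert^2}=-\delta\,\im\frac{P_q'(z)}{P_q(z)}\le2\ell\tau=\ell^{-4}.\]
    Hence every zero satisfies $\lvert z-\zeta\rvert\ge\ell^2\delta$, and the claim follows.

    In particular $w$ is not quiet. Let $u$ be its shortest prefix with $\vartheta(u)\ge\tau$, and write $w=uv$. Then $u^-$ is quiet, so $N_{u^-}(J)=0$. Applying Lemma \ref{lemma cut}(2) to $u$ and to $w$, in both cases at the last letter of $u$, we get
    \[N_u(J)\le1\qquad\text{and}\qquad N_v(J)\ge N_w(J)-1\ge1 .\]
    Thus $v$ is nonempty and resonant.

    Next we show that $u$ is resonant. Up to a real constant, $F_u(z)$ is a product of at most $2\ell$ factors $(z-\zeta)^{\pm1}$, where $\zeta$ is either $0$ or a zero of $P_uP_{u^-}$. Since $\lvert\sin(x+y)\rvert\le\lvert\sin x\rvert+\lvert\sin y\rvert$, we have $\tau\le\vartheta(u)\le\sum\delta/\lvert z-\zeta\rvert$, the sum being over these factors. One of them therefore satisfies
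    \[\lvert z-\zeta\rvert\le2\ell\delta/\tau=4\ell^6\delta\le\ell^7\delta\le1 .\]
    This excludes $\zeta=0$, so $u$ is resonant.

    It remains to estimate the cost of the cut. By \eqref{eq distance}, $e^{d(z,z')}\le4\rho$. The Lipschitz properties of $\log\im F_u$ and $\log\lvert F_u\rvert$ give
    \[\sin\arg F_u(z')\ge\tau':=\frac{\tau}{16\rho^2}=\frac1{32\,\ell^5\rho^2},\]
    and so $\arg F_u(z')\in[\tau',\pi-\tau']$. By \eqref{eq continuant},
    \[P_w(z')=P_u(z')P_v(z')(1-\xi),\qquad\xi=F_u(z')F_{\overline v}(z')/(z')^2 .\]
    Here $\arg F_{\overline v}(z')\in(0,\pi)$ and $0<2\arg z'\le\delta'\le\tau'/2$. Hence $\xi$ has an argument in $[\tau'/2,\,2\pi-\tau']$, which implies that $\lvert1-\xi\rvert\ge\sin(\tau'/2)\ge\tau'/4$. Together with Lemma \ref{lemma pingpong}, this gives $\lvert R_w(z')\rvert\ge\frac{\tau'}{8}\lvert R_u(z')R_v(z')\rvert$, as required.
\end{proof}

\section{Proofs of the main results}\label{section results}
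Fix an admissible function $\phi$ and a number $0<\gamma<\frac16$, and put
\[\alpha=1-3\gamma,\qquad\Theta=\frac1{1-e^{-\gamma}}.\]
The words ``large'' and ``small'' below refer to thresholds that depend only on $\phi$ and $\gamma$. Our scales are
\[\delta_j=2^{-j^2},\qquad\rho_j=\delta_j/\delta_{j+1}=2^{2j+1},\qquad\ell_j=j^5 .\]
We will often use that for large $j$, any fixed power of $\ell_j$ is smaller than any fixed positive power of $\rho_j$, and any fixed power of $\rho_j$ is smaller than any fixed positive power of $\delta_j^{-1}$.

An \emph{interval of level $j$} is an interval $I=[k\delta_j,(k+1)\delta_j]\subseteq[3,4]$ with $k\in\Z$. It is the union of $\rho_j$ intervals of level $j+1$, its \emph{children}. Let $a_I$ be the midpoint of $I$ and let $z_I=a_I+i\delta_j$. We say that a word is resonant for $I$ if it is resonant for $(z_I,\ell_j)$, and we give every word the weight
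\[W_I(w)=p(w)\,e^{(1/j-3\gamma)\lvert w\rvert}\,\lvert R_w(z_I)\rvert^{-\alpha}.\]

\begin{definition}\label{def good}
    An interval $I$ of level $j$ is \emph{good} if
    \begin{align}
        \sum_{\lvert w\rvert\le\ell_j}W_I(w)&\le\Big(2-\frac1j\Big)\Theta,\label{eq good 1}\\
        \sum_{\substack{\lvert w\rvert\le\ell_j\\w\text{ resonant for }I}}W_I(w)&\le\delta_j^\gamma .\label{eq good 2}
    \end{align}
\end{definition}

Near the threshold all intervals of a suitable level are good, because resonant words are long.

\begin{lemma}\label{lemma base}
    Let $t>0$ be small and let $j_0=\lfloor\frac12\gamma^{1/2}t^{-1/4}\rfloor$. Then every interval $I\subseteq[4-t,4]$ of level $j_0$ is good.
\end{lemma}
\begin{proof}
    We have $\log(1/\delta_{j_0})\le j_0^2\le\gamma/(4\sqrt t)$. For small $t$ it follows that $\sqrt{2t}\,(2+\log(1/\delta_{j_0}))\le\gamma$, and also $1/j_0\le\gamma$. By Lemma \ref{lemma start},
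    \[W_I(w)\le p(w)e^{-\gamma\lvert w\rvert}.\]
    The numbers $p(w)$ sum to $1$ over the words of each length, so \eqref{eq good 1} holds.

    For small $t$ we also have $\ell_{j_0}^7\delta_{j_0}\le t$. If $w$ is resonant for $I$, then $P_w$ or $P_{w^-}$ has a zero in $[4-2t,4]$, and so $\lvert w\rvert\ge(2t)^{-1/2}$ by Lemma \ref{lemma long}. The sum in \eqref{eq good 2} is therefore at most
    \[\Theta e^{-\gamma/\sqrt{2t}}\le e^{-\gamma^2/(4\sqrt t)}\le\delta_{j_0}^\gamma .\qedhere\]
\end{proof}

\begin{proposition}\label{prop step}
    Let $j$ be large and let $I$ be a good interval of level $j$. Then the proportion of children of $I$ that are not good is at most $\rho_j^{-\gamma}$.
\end{proposition}
\begin{proof}
    Write $\ell=\ell_j$, $\delta=\delta_j$, $\delta'=\delta_{j+1}$ and $\rho=\rho_j$. For every child $I'$, Proposition \ref{prop split} applies with $z=z_I$ and $z'=z_{I'}$, and the interval $J$ that appears there does not depend on $I'$. Divide the words of length at most $\ell$ into three sets $\W_0,\W_1,\W_2$, according to whether $N_w(J)$ is $0$, $1$ or at least $2$. All words in $\W_1\cup\W_2$ are resonant for $I$.

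    Fix a child $I'$ and define
    \[W'(w)=p(w)\,e^{(1/j-3\gamma)\lvert w\rvert}\,\lvert R_w(z_{I'})\rvert^{-\alpha}.\]
    Thus
    \begin{equation}\label{eq slack}
        W_{I'}(w)=e^{-\lvert w\rvert/(j(j+1))}\,W'(w)\le W'(w).
    \end{equation}
    By parts (1) and (2) of Proposition \ref{prop split},
    \begin{equation}\label{eq compare}
        W'\le(1+8/\ell)W_I\quad\text{on }\W_0,\qquad W'\le6\rho^\alpha W_I\quad\text{on }\W_0\cup\W_1 .
    \end{equation}

    \emph{Words with several resonances.} Let $X_1$ be the sum of $W'$ over the words of $\W_0\cup\W_1$ that are resonant for $I$, and let $X_2$ be its sum over $\W_2$. Both sums are finite. By \eqref{eq good 2} and \eqref{eq compare}, $X_1\le6\rho\delta^\gamma$. Put $\beta=256\,\ell^5\rho^2$. By Proposition \ref{prop split}(3), every $w\in\W_2$ can be written as $uv$, where $u$ is counted in $X_1$, $v$ is counted in $X_1$ or in $X_2$, and $W'(w)\le\beta W'(u)W'(v)$. Hence
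    \[X_2\le\beta X_1(X_1+X_2).\]
    For large $j$ we have $\beta X_1\le\frac12$, and therefore
    \begin{equation}\label{eq X2}
        X_2\le2\beta X_1^2\le\delta^{3\gamma/2}.
    \end{equation}
    Combining this with \eqref{eq good 1} and \eqref{eq compare}, we get
    \begin{equation}\label{eq short}
        \sum_{\lvert w\rvert\le\ell}W'(w)\le\Big(1+\frac8\ell\Big)\Big(2-\frac1j\Big)\Theta+X_1+X_2\le\Big(2-\frac1j+\frac{17}{j^5}\Big)\Theta\le2\Theta .
    \end{equation}

    \emph{Longer words.} For large $j$ we have $\ell_{j+1}\le2\ell$. A word with $\ell<\lvert w\rvert\le\ell_{j+1}$ can thus be written as $u\sigma v$ with $\lvert u\rvert=\ell$ and $\lvert v\rvert<\ell$. By Lemma \ref{lemma cut}(3),
    \[W'(w)\le p_\sigma\,eC_0(\delta')^{-1}\,W'(u)W'(v).\]
    Using \eqref{eq slack} and \eqref{eq short}, we find that for large $j$,
    \begin{equation}\label{eq longer}
        \sum_{\ell<\lvert w\rvert\le\ell_{j+1}}W_{I'}(w)\le e^{-j^4/(j+1)}\cdot eC_0\,2^{(j+1)^2}\cdot(2\Theta)^2\le\delta .
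    \end{equation}
    Since $17j^{-5}+\delta\le\frac1j-\frac1{j+1}$ for large $j$, the bounds \eqref{eq short} and \eqref{eq longer} show that every child satisfies \eqref{eq good 1}.

    \emph{Excluding children.} Let $Y(I')$ be the sum of $W'$ over the words of $\W_0\cup\W_1$ that are resonant for $I'$. By \eqref{eq X2} and \eqref{eq longer}, the sum in \eqref{eq good 2} for $I'$ is at most $Y(I')+\delta^{3\gamma/2}+\delta$. For large $j$ we have $\delta^{3\gamma/2}+\delta\le\frac12(\delta')^\gamma$. So $I'$ is good unless $Y(I')>\frac12(\delta')^\gamma$.

    We now let $I'$ vary. Suppose that $w\in\W_0\cup\W_1$ is resonant for a child $I'$. Then $P_wP_{w^-}$ has a zero within distance $\ell_{j+1}^7\delta'\le\delta$ of $a_{I'}$. This zero lies in $J$, so $w$ is resonant for $I$. By Lemma \ref{lemma cut}(2), $N_{w^-}(J)\le2$, and hence $P_wP_{w^-}$ has at most three zeros in $J$. Each of them is within distance $\ell_{j+1}^7\delta'$ of the midpoints of at most $3\ell_{j+1}^7$ children. It follows that $w$ is resonant for at most $9\ell_{j+1}^7$ children. By \eqref{eq compare} and \eqref{eq good 2},
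    \[\sum_{I'}Y(I')\le9\ell_{j+1}^7\cdot6\rho^\alpha\cdot\delta^\gamma .\]
    The number of children with $Y(I')>\frac12(\delta')^\gamma$ is therefore at most
    \[108\,\ell_{j+1}^7\,\rho^{\alpha+\gamma}=108\,\ell_{j+1}^7\,\rho^{1-2\gamma}\le\rho^{1-\gamma}\]
    for large $j$. As $I$ has $\rho$ children, this completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{word theorem}]
    Let $p_0=\min_\sigma p_\sigma$, and choose $\gamma$ so small that
    \[\frac{3\gamma}{\alpha}\Big(1+\log\frac1{p_0}\Big)\le\eps .\]
    Let $t$ be small and let $j_0$ be as in Lemma \ref{lemma base}. We keep all intervals of level $j_0$ that are contained in $[4-t,4]$, and at each later level we keep the good children of the intervals already kept. Let $\Omega$ be the set of points that lie in a kept interval of every level $j\ge j_0$. By Lemma \ref{lemma base} and Proposition \ref{prop step}, the measure of $[4-t,4]\setminus\Omega$ is at most
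    \[\delta_{j_0}+\sum_{j\ge j_0}2^{-\gamma(2j+1)}\le\exp(-\kappa t^{-1/4}),\]
    where $\kappa>0$ depends only on $\gamma$.

    Let $\mu\in\Omega$ and let $w$ be any word. For each $j\ge j_0$ choose a good interval $I_j$ of level $j$ that contains $\mu$. As soon as $\ell_j\ge\lvert w\rvert$, the bound \eqref{eq good 1} gives
    \[\lvert R_w(z_{I_j})\rvert^\alpha\ge(2\Theta)^{-1}p(w)e^{-3\gamma\lvert w\rvert}.\]
    Since $z_{I_j}\to\mu$, the same holds for $R_w(\mu)$. Finally, $1/\alpha=1+3\gamma/\alpha$ and $p(w)\ge p_0^{\lvert w\rvert}$, so our choice of $\gamma$ yields
    \[\lvert R_w(\mu)\rvert\ge(2\Theta)^{-1/\alpha}e^{-\eps\lvert w\rvert}p(w).\qedhere\]
\end{proof}

We now return to the maps $f_\mu$. Almost every orbit avoids the finitely many circles on which $f_\mu$ is not differentiable. By the subadditive ergodic theorem, the Lyapunov exponent $\chi_\mu=\lim_n\frac1n\log\lVert Df_\mu^n\rVert$ exists almost everywhere and in $L^1$. We use Pesin's entropy formula
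\begin{equation}\label{eq pesin}
    h(f_\mu)=\int_{\T^2}\chi_\mu ,
\end{equation}
in its version for volume-preserving smooth maps with singularities \cite[Parts III and IV]{ks}. Its hypotheses hold here: away from these circles $f_\mu$ is locally affine, with bounded derivative and inverse derivative, and the $r$-neighborhood of the circles has area $O(r)$.

\begin{proof}[Proof of Theorem \ref{general theorem}]
    Let $\mu$ satisfy the conclusion of Theorem \ref{word theorem}. For a point of $\T^2$, let $x_k$ be the first coordinate of its $k$-th iterate, and put $\sigma_k=\phi'(x_{k-1})$ and $w=\sigma_1\cdots\sigma_n$. At almost every point $Df_\mu^n=M_w(\mu)$, and $\lvert P_w(\mu)\rvert\le\sqrt2\,\lVert M_w(\mu)\rVert$. Theorem \ref{word theorem} and Lemma \ref{lemma pingpong} give
    \[\log\lVert Df_\mu^n\rVert\ge\sum_{k=2}^n\log\lambda(\sigma_{k-1},\sigma_k)+\sum_{k=1}^n\log p_{\sigma_k}-\eps n-\log(\sqrt2C).\]
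    Both $f_\mu$ and the map $(x,y)\mapsto(x,\,x+y+\mu\phi(x))$ preserve area. Hence every pair $(x_{k-1},x_k)$ is uniformly distributed on $\T^2$, and two consecutive letters of $w$ are independent, each with distribution $(p_\sigma)$. Integrating over $\T^2$, we obtain
    \[\int_{\T^2}\log\lVert Df_\mu^n\rVert\ge(n-1)\Lambda(\phi)-nH(\phi)-\eps n-\log(\sqrt2C).\]
    We conclude by dividing by $n$, letting $n\to\infty$ and applying \eqref{eq pesin}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tent theorem}]
    The function \eqref{eq tent} is admissible, with $S=\{\pm1\}$ and $p_{1}=p_{-1}=\frac12$. We have
    \[\lambda(1,1)=5,\qquad\lambda(-1,1)=6,\qquad\lambda(1,-1)=2,\qquad\lambda(-1,-1)=1 .\]
    Therefore
    \[\Lambda(\phi)-H(\phi)=\tfrac14\log60-\log2=\tfrac14\log\tfrac{15}4=0.3304\ldots,\]
    and the entropy bound is Theorem \ref{general theorem} with $\eps=10^{-4}$. For small $t$ we have $\exp(-\kappa t^{-1/4})<t$, and we saw in the introduction that the island exists for every $\mu\in(0,4)$.
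\end{proof}

\section{Discussion and questions}\label{section discussion}
We end with some questions that our method does not answer.
\begin{enumerate}
    \item Does the piecewise linear standard map have positive entropy for almost every, or even every, $\mu$ in some interval $(4-t,4)$? Theorem \ref{word theorem} cannot hold on such an interval. When all letters of $w$ equal $-1$, the zeros of $P_w$ are the numbers \eqref{eq eigenvalues}, and these are dense in $(0,4)$. To treat the excluded parameters, it seems that one needs to know how often a given resonant word occurs along a typical orbit.

    \item As $\mu\to4$ through the parameters of Theorem \ref{tent theorem}, does $h(f_\mu)$ tend to $h(f_4)$, and does the area of $\{\chi_\mu>0\}$ tend to $1$? We expect that both do. The loss $H(\phi)$ in our estimate accounts for the worst words, and we have not shown that these words are rare.

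    \item What happens for small $\mu$? Our argument needs the expansion to exceed the entropy of the slopes. For the function \eqref{eq tent} the latter is $\log2$, whereas the expansion tends to $0$ with $\mu$. It would be interesting to know whether the parameters of \cite{woj82} are density points of the set of parameters with positive entropy.

    \item For Chirikov's map the slopes fill an interval, so there is no finite alphabet over which to sum. Can one replace the sum over all words by a sum over the itineraries that actually occur, with the slopes recorded to a precision that depends on the scale?
\end{enumerate}

\end{document}
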